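# Non-uniqueness for Quasilinear Wave Equations in Lipschitz Regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a system of quasilinear wave equations $g^{\mu\nu}(u)\partial_\mu\partial_\nu u=Q(u)(\partial u,\partial u)$, a smooth solution can be continued as long as it remains Lipschitz. We show that the Lipschitz bound does not imply uniqueness. For an explicit system in dimension $3+1$, with a single metric and polynomial coefficients, and for every $\alpha<\frac18$, we construct a continuum of $C^{1,\alpha}$ solutions that coincide for $t\le0$. All of them are limits of smooth solutions.

Furthermore, we prove that uniqueness holds in $C^{1,1/2}$, and that it holds in the Lipschitz class under a null condition. If the components may have different metrics, the exponent $\frac12$ is sharp.

## 1 Introduction

Systems of the form
$$g^{\mu\nu}(u)\,\partial_\mu\partial_\nu u^I=Q^I(u)(\partial u,\partial u),\qquad I=1,\dots,N,\tag{1.1}$$
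with a Lorentzian metric $g(u)$ and quadratic forms $Q^I(u)$, have been central to hyperbolic analysis since Einstein's equations were solved in wave coordinates [5]. The energy method gives well-posedness in $H^s(\mathbb R^d)$ for $s>\frac d2+1$ [10]. Dispersive methods lowered this exponent [2, 13], down to $s>2$ for $d=3$ [19]. This is optimal in general [16], although Einstein's equations can be treated at the endpoint [14].

The basic control quantity in this theory is the gradient. Sobolev norms stay finite as long as $\partial u\in L^1_tL^\infty_x$, see [21, Section 3]. For semilinear wave equations, and for symmetric hyperbolic systems of first order, a bound on the gradient also gives uniqueness. For (1.1), the uniqueness theorems in [10, 19, 24] require Sobolev regularity well above that of a Lipschitz function. They leave open the following question.

*Is a Lipschitz solution of (1.1) determined by its past?*

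The difficulty appears in the equation for the difference $w$ of two solutions, which contains terms of the types $w\,\partial^2u$ and $\partial u\,\partial w$. For Lipschitz $u$, the first can be handled if $w$ is measured in $L^2$, and the second if it is measured in $H^1$.

Non-uniqueness is known in rougher situations. Colombini, Jannelli and Spagnolo [7] obtained it for linear equations with Hölder coefficients. Convex integration yields it for continuous solutions of conservation laws [4], for weak solutions of semilinear wave equations [18], and for a nonlinear Lamé system whose principal part depends on $\partial u$ [17]. These examples lie below the regularity that controls the energy estimates. The examples of Eperon, Reall and Sbierski [8] are smooth, but they concern global developments, and local uniqueness holds for them.

We answer the question in the negative. To our knowledge this is the first counterexample to local uniqueness for (1.1) in which the continuation norm is finite. Write $M=(-1,1)\times\mathbb R^d$. Our main results are:

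**Theorem** (Theorem 5.1). *There is a system (1.1) with $d=3$ and polynomial $g$ and $Q$ which has, for every $0<\alpha<\frac18$, a continuum of solutions in $C^{1,\alpha}(M)$ that coincide for $t\le 0$. Each is a limit in $C^{1,\alpha}(M)$ of smooth solutions.*

and

**Theorem** (Theorem 5.2). *Two Lipschitz solutions that coincide for $t\le0$ are equal if their gradients belong to $L^\infty_tC^{1/2}_x$, or if the system satisfies the null condition of Definition 2.2.*

The first part of Theorem 5.2 also covers systems with several metrics. In the Appendix we show that it is sharp in that class, see Theorem 6.1.

The counterexample consists of infinitely many amplifiers, placed in regions that accumulate at the origin. Each turns a small constant perturbation of the metric into a much larger one, which is the input of the next. A single metric makes such an amplifier hard to build. Waves that travel in the same direction are delayed equally, and the only three-wave resonances are collinear, in contrast to the systems with several speeds studied in [12]. We therefore use four steps:

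1. The input dephases waves of frequency $k$, so that they imprint a static grating on the metric.
2. The grating deflects a wave of frequency $\lambda\approx k^2$ by Bragg scattering.
3. The deflected wave interacts with a collinear one and generates a second harmonic.
4. The harmonic beats against a reference wave and produces a non-oscillating output.

For waves that are bounded in $C^{1,\alpha}$ the gain is about $k^{1-8\alpha}$.

Several general ideas are borrowed. Constructions on time intervals that accumulate at the initial time are classical in the linear theory [7]. Instability is converted into non-uniqueness in [11, 23], and the practice of designing a nonlinearity to carry out a prescribed cascade follows Tao [20]. The uniqueness proof smooths the coefficients at a variable scale, as in [3, 6, 22], and then chooses that scale in the manner of Yudovich [25]. Differences of solutions are measured near $H^{1/2}$, as they are in [1].

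### 1.1 The Smooth Setting

We write $z=(t,x)$ and $\Box=\partial_t^2-\Delta$. Greek indices run over spacetime, and summed Latin indices over space. In $\mathbb R^{1+3}$, let $E$ be the forward solution operator of $\Box$. The convolution kernels of $E$ and $E^2$ are
$$\frac{\delta_0(t-|x|)}{4\pi|x|}\qquad\text{and}\qquad\frac1{8\pi}\mathbf 1_{\{t>|x|\}},\tag{1.2}$$
where $\delta_0$ is the Dirac measure. The second formula follows from $\Box\mathbf 1_{\{t>|x|\}}=2|x|^{-1}\delta_0(t-|x|)$. Thus, strictly inside the future of the support of a test function $\rho$, the function $E\rho$ vanishes and $E^2\rho$ equals the constant $\frac1{8\pi}\int\rho$.

Fix the set $Z=\{|t|\le3,\ |x|\le5\}$. We use the classical theory in the following form, whose proof is recalled in Section 6.1.

**Proposition 1.1.** *Given $N$ and $l\ge2$, there are $l'$ and $c,C>0$ with the following property. Let $G^{ij}(z,\delta,W)$ and $F(z,\delta,W,\partial W)$ be polynomials of degree at most two in $(\delta,W,\partial W)$ without constant term, where $W\in\mathbb R^N$ and the $G^{ij}$ are real scalars. Suppose that their coefficients are smooth, are supported in $Z\cap\{t>-1\}$, and have $C^{l'}$ norm at most one. Then for $|\delta|\le c$ the problem*
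$$\Box W=G^{ij}\partial_i\partial_jW+F,\qquad W=0\ \text{ for }t\le-1,$$
*has a smooth solution on $\mathbb R^{1+3}$. It depends continuously on $\delta$ in $C^l(Z)$ and satisfies*
$$\|W\|_{C^l(Z)}\le C|\delta|,\qquad\|W-\delta\dot W\|_{C^l(Z)}\le C\delta^2.$$
*Here $\dot W$ solves the problem linearised at $(\delta,W)=(0,0)$, with $\dot\delta=1$.*

## 2 The Lipschitz Setting

### 2.1 Solutions

We consider the more general systems
$$\partial_\mu\big(g_I^{\mu\nu}(u)\partial_\nu u^I\big)=F^I(u,\partial u),\qquad I=1,\dots,N,\tag{2.1}$$
with smooth $F^I$ and smooth symmetric $g_I$, normalised by $g_I^{00}=1$. There is no summation over $I$. System (1.1) is understood in this form, with $g_I=g$ and $F^I=Q^I+\partial_\mu(g^{\mu\nu}(u))\partial_\nu u^I$.

**Definition 2.1.** A *Lipschitz solution* is a function $u\in W^{1,\infty}(M;\mathbb R^N)$ that satisfies (2.1) in the sense of distributions and for which the matrices $(-g_I^{ij}(u(z)))$ are uniformly positive definite on $M$.

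All Hölder spaces below consist of bounded functions with uniform Hölder bounds.

**Definition 2.2.** System (2.1) satisfies the *null condition* if $g_I=g$ for all $I$ and
$$F^I=\sum_{J,K}\big(\Gamma^I_{JK}(u)g^{\mu\nu}(u)+B^{I\mu\nu}_{JK}(u)\big)\partial_\mu u^J\partial_\nu u^K,$$
where $\Gamma$ and $B$ are smooth and $B$ is antisymmetric in $\mu,\nu$.

### 2.2 The System

Let $d=3$. The real unknowns are $s_1,\dots,s_5,\tilde s_1,\dots,\tilde s_5,\tau,f,h$. The complex unknowns are collected in
$$V=(v_1,\dots,v_4,\ p_1,\dots,p_5,\ U).$$
This gives $N=33$ real components. Set $S=s_1\cdots s_5$ and $\tilde S=\tilde s_1\cdots\tilde s_5$, and let
$$a=\operatorname{Im}(v_1v_2-v_3v_4),\qquad q=\partial_tp_1\,\partial_tp_2-\partial_tp_3\,\partial_tp_4 .$$
The metric is defined by
$$P=g^{\mu\nu}(u)\partial_\mu\partial_\nu=\Box-Sh\,\partial_1\partial_2-Sa\,\partial_2\partial_3,$$
and the system is
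$$\begin{aligned}
&Ps_j=P\tilde s_j=P\tau=Pv_j=Pp_j=0,\\
&PU=Sq,\qquad Pf=-\tilde S\operatorname{Re}\big(\partial_tU\,\overline{\partial_tp_5}\big),\qquad Ph=f\,(\partial_t\tau)^2.
\end{aligned}\tag{2.2}$$
It has the form (1.1) with polynomial coefficients. The positivity required in Definition 2.1 holds whenever $|Sh|,|Sa|\le\frac12$. In all our solutions $\tau=t$, so that the last equation reads $Ph=f$.

## 3 Linear Wave Equations

### 3.1 Oscillating Sources

Let $k$ be a large parameter. An *amplitude* is a $k$-dependent smooth function on $\mathbb R^{1+3}$ that vanishes for $t\le-1$ and stays bounded in $C^\infty_{\rm loc}$ as $k\to\infty$. For functions, the symbols $o(1)$ and $O(k^{-\infty})$ refer to this topology. For a unit vector $\theta$ put
$$T_\theta b(t,x)=\int_0^\infty b(t-r,x-r\theta)\,dr,$$
so that $(\partial_t+\theta\cdot\nabla)T_\theta b=b$. The next lemma is the usual geometric optics expansion [15].

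**Lemma 3.1.** *Let $\varphi=\zeta\cdot x-\omega t$ with $k\le|\omega|\le k^3$ and $|\zeta|\le k^3$, and let $D=|\zeta|^2-\omega^2$. Let $b$ be an amplitude supported in a fixed compact set $K$.*

*(a) If $D=0$ and $\theta=\zeta/\omega$, then $E(be^{i\varphi})=\frac{i}{2\omega}\,(T_\theta b+o(1))\,e^{i\varphi}$.*

*(b) If $|D|\ge ck^{\epsilon}(|\omega|+|\zeta|)$ for fixed $c,\epsilon>0$, then $E(be^{i\varphi})=D^{-1}b'e^{i\varphi}$, where $b'$ is an amplitude that is $O(k^{-\infty})$ outside $K$.*

*Proof.* We have $\Box(e^{i\varphi}Y)=e^{i\varphi}(D+L)Y$ with $L=-2i(\omega\partial_t+\zeta\cdot\nabla)+\Box$. In the two cases take, respectively,
$$Y=\sum_{j=0}^{m}\Big(\frac i{2\omega}\Big)^{j+1}(-T_\theta\Box)^jT_\theta b,\qquad Y=D^{-1}\sum_{j=0}^m(-L/D)^jb .$$
Then $(D+L)Y-b$ is $O(k^{-m-1})$ in case (a) and $O(k^{-\epsilon(m+1)})$ in case (b). In case (b), $Y$ is supported in $K$.

The operator $E$ commutes with derivatives and is continuous on locally bounded functions supported in $\{t\ge-1\}$. Each derivative of $e^{\pm i\varphi}$ costs at most $k^3$. Hence $e^{-i\varphi}E(be^{i\varphi})-Y$ is smaller than any given power of $k$ in any given $C^l_{\rm loc}$, once $m$ is large. ∎

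### 3.2 Energy Estimates below $H^1$

In this subsection $d$ is arbitrary and Sobolev norms are taken in $x$.

**Lemma 3.2.** *Let $g\in W^{1,\infty}(M)$ be symmetric, with $g^{00}=1$ and $(-g^{ij})$ uniformly positive definite, and let $0\le\sigma\le\frac12$. Suppose that $W,\partial W,J^\mu\in L^\infty_tH^\sigma$ and $R\in L^\infty_tH^{\sigma-1}$ vanish for $t<0$, and that*
$$\partial_\mu(g^{\mu\nu}\partial_\nu W+J^\mu)=R.$$
*Then $\Pi=g^{0\nu}\partial_\nu W+J^0$ satisfies*
$$\|W(t)\|_{H^\sigma}+\|\Pi(t)\|_{H^{\sigma-1}}\le C\int_0^t\big(\|J\|_{H^\sigma}+\|R\|_{H^{\sigma-1}}\big)\,dt'$$
*for almost every $t>0$, with $C$ independent of $\sigma$.*

*Proof.* Put $H^{ij}=g^{0i}g^{0j}-g^{ij}$. The equation is equivalent to
$$\begin{aligned}
\partial_tW+g^{0j}\partial_jW-\Pi&=-J^0,\\
\partial_t\Pi+\partial_j(g^{0j}\Pi)-\partial_i(H^{ij}\partial_jW)&=R-\partial_j(J^j-g^{0j}J^0).
\end{aligned}$$
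Assume first that $g$ is smooth with bounded derivatives. Differentiating $\int(\Pi^2+H^{ij}\partial_iW\partial_jW+W^2)\,dx$ shows that the homogeneous evolution is bounded on $H^1\times L^2$ in both time directions. The bound depends only on $\|g\|_{W^{1,\infty}}$ and the positivity constant.

This evolution preserves the pairing $\int(W\Pi'-\Pi W')\,dx$ of two solutions. By duality it is bounded on $L^2\times H^{-1}$, and by interpolation on $H^\sigma\times H^{\sigma-1}$. Duhamel's formula gives the estimate.

In general, replace $g$ by mollifications $g_m$ and add $(g-g_m)^{\mu\nu}\partial_\nu W$ to $J^\mu$. Multiplication by $g-g_m$ tends to zero in norm on $L^2$ and is uniformly bounded on $H^1$. It therefore tends to zero on $H^\sigma$, and we can pass to the limit. ∎

We also need a product estimate. If $X$ is bounded and $|X(x)-X(y)|\le\varpi(|x-y|)$, then, uniformly for $\frac14\le\sigma\le\frac34$,
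$$\|XW\|_{H^\sigma}^2\le C\Big(\|X\|_{L^\infty}^2+\int_0^1\varpi(r)^2r^{-1-2\sigma}dr\Big)\|W\|^2_{H^\sigma}.\tag{3.1}$$
To see this, insert $X(x)(W(x)-W(y))+(X(x)-X(y))W(y)$ into the Gagliardo seminorm restricted to $|x-y|<1$.

## 4 Support and Gain of the Amplifiers

This section contains three lemmas. The first shows that products of plane waves can confine the nonlinear terms of (2.2) to a sequence of small regions. The other two describe the evolution in one region.

### 4.1 Support

Let $\theta_1,\theta_2,\theta_3$ be unit vectors in the plane $x_2=0$ with sum zero, and let $\theta_4=-\theta_5=(0,1,0)$. Put $\ell_j=t-\theta_j\cdot x$. Then
$$\tfrac13(\ell_1+\ell_2+\ell_3)=\tfrac12(\ell_4+\ell_5)=t.\tag{4.1}$$
A smooth function of a single $\ell_j$ is annihilated by $\Box$, $\partial_1\partial_2$ and $\partial_2\partial_3$. It is therefore annihilated by $P$, whatever the other unknowns are.

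Set $\theta_\pm=(0,1,\pm1)/\sqrt2$ and $z_*=(2,2\theta_+)$. Choose $\kappa\in C_c^\infty(-1,1)$ with $0\le\kappa\le1$ and $\kappa(0)=1$, and define
$$\chi=\prod_{j=1}^5\kappa(\ell_j),\qquad\tilde\chi(z)=\chi(z-z_*).$$
On $\operatorname{supp}\chi$ we have $|t|<1$, $|x_2|<1$ and $\frac32(x_1^2+x_3^2)=\sum_{j\le3}(\theta_j\cdot x)^2<12$. Hence
$$\operatorname{supp}\chi\subset\{|t|<1,\ |x|<3\},\qquad\operatorname{supp}\tilde\chi\subset\{1<t<3,\ |x|<5\}.\tag{4.2}$$
For $n\ge1$ let
$$t_n=100^{-n},\quad r_n=t_n/1000,\quad\eta_n=2^{-n^2},\quad y_n(z)=\frac{z-(t_n,0)}{r_n},\quad Z_n=y_n^{-1}(Z).$$
For an integer $n_0\ge2$, to be fixed later, we define
$$s_j=\sum_{n\ge n_0}\eta_n^{1/5}\kappa\big(\ell_j(y_n)\big),\qquad\tilde s_j=\sum_{n\ge n_0}\eta_n^{1/5}\kappa\big(\ell_j(y_n-z_*)\big).\tag{4.3}$$
These are functions of $\ell_j$ alone. They are smooth with bounded derivatives, since $\sum_n\eta_n^{1/5}r_n^{-l}<\infty$ for every $l$.

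**Lemma 4.1.**

*(a) We have $S=\sum_{n\ge n_0}\eta_n\,\chi\circ y_n$ and $\tilde S=\sum_{n\ge n_0}\eta_n\,\tilde\chi\circ y_n$.*

*(b) Let $\rho$ be smooth and supported in $Z_n$, and let $n'\ne n$. Near $Z_{n'}$ we have $E\rho=0$. Moreover, near $Z_{n'}$ the function $E^2\rho$ equals $\frac1{8\pi}\int\rho$ if $n'<n$, and vanishes if $n'>n$.*

*(c) For every unit vector $\theta$, the slab $\{|t-\theta\cdot x-t_n|\le10r_n\}$ is disjoint from $Z_{n'}$ for all $n'\neq n$.*

*Proof.* (a) The $n$-th summands in (4.3) are supported where $|\ell_j-t_n|\le0.005\,t_n$. Suppose that a product of five summands, with indices $n_1,\dots,n_5$, is non-zero at some point, and let $n=\min_j n_j$. At that point $\ell_j/t_n$ lies within $0.011$ of $1$ if $n_j=n$, and within $0.011$ of $0$ otherwise.

Let $m$ and $m'$ count the indices equal to $n$ among $n_1,n_2,n_3$ and among $n_4,n_5$, respectively. By (4.1), $|m/3-m'/2|\le0.022$, so $2m=3m'$. Since $m+m'>0$, this forces $m=3$ and $m'=2$. Thus only products with five equal indices survive.

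(b) On $Z_n$ we have $|t-t_n|\le0.003\,t_n$ and $|x|\le0.005\,t_n$. For $n'<n$, every point of $Z_{n'}$ is therefore in the open future cone of every point of $Z_n$. Now apply (1.2).

(c) On the slab, $(t-\theta\cdot x)/t_n\in[0.99,1.01]$. On $Z_{n'}$, $(t-\theta\cdot x)/t_{n'}\in[0.992,1.008]$. ∎

### 4.2 Gain

Fix $0<\alpha<\beta<\frac18$, and then $\epsilon\in(0,1)$ so small that
$$\gamma:=(2-\epsilon)(1-3\beta)-1-2\beta>0 .$$
For large $k$ put
$$\lambda=k^{2-\epsilon},\qquad\Omega=(\lambda^2+k^2)^{1/2},\qquad A=k^{-1-\beta},\qquad B=\lambda^{-1-\beta}.$$
Then $k\lambda^4A^2B^3=k^\gamma$ and $\Omega/\lambda\to1$. Consider the null phases
$$\begin{gathered}
\varphi_{1,2}=k(x_1\mp t),\qquad\varphi_{3,4}=k\big(x_1\pm(x_2-\sqrt2\,t)\big),\\
\psi_{1,2}=\lambda\theta_+\cdot x\pm kx_1-\Omega t,\qquad\psi_{3,4}=\lambda\theta_+\cdot x\pm k\theta_-\cdot x-\Omega t,\qquad\psi_5=2\psi_1 .
\end{gathered}$$
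Let $V^0$ be the free wave with components
$$v_j^0=Ae^{i\varphi_j},\qquad p_j^0=Be^{i\psi_j},\qquad U^0=0.$$
Since $\varphi_1+\varphi_2=\varphi_3+\varphi_4=2kx_1$ and $\psi_1+\psi_2=\psi_3+\psi_4$, both $a$ and $q$ vanish identically at $V^0$.

For $\delta\in\mathbb R$ and $k^{-1}\le\eta\le1$, we study the equations for $V$ in (2.2) with $S=\eta\chi$ and $h=\delta$:
$$\Box V=\eta\chi\big(\delta\,\partial_1\partial_2V+a\,\partial_2\partial_3V+(0,\dots,0,q)\big),\qquad V=V^0\ \text{ for }t\le-1.\tag{4.4}$$
The corresponding source for $f$ is
$$\rho=-\eta\tilde\chi\operatorname{Re}\big(\partial_tU\,\overline{\partial_tp_5}\big).$$
For $\delta=0$ the solution is $V^0$, and $\rho=0$. A dot denotes linearisation in $\delta$ at this solution. Since $\partial_3v_j^0=0$ and $U^0=0$, the linearised problem is
$$\begin{aligned}
\dot v_j&=\eta E(\chi\,\partial_1\partial_2v_j^0),\\
\dot p_j&=\eta E\big(\chi\,\partial_1\partial_2p^0_j+\chi\dot a\,\partial_2\partial_3p_j^0\big),\\
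\dot U&=\eta E(\chi\dot q).
\end{aligned}\tag{4.5}$$

**Lemma 4.2.** *There is $c_0>0$ such that $\int\dot\rho\,dz=(c_0+o(1))\,\eta^4k^\gamma$ as $k\to\infty$, uniformly in $\eta$.*

*Proof.* Let $\vartheta_{3,4}=(\pm1,1,0)/\sqrt2$ and define
$$b_1=T_{\vartheta_3}\chi+T_{\vartheta_4}\chi,\qquad b_2=T_{\theta_+}(\chi b_1),\qquad b_3=T_{\theta_+}(\chi b_2).$$
These functions are non-negative and independent of $k$. As $\chi>0$ near the origin, so are $b_1$ and $b_2$. Hence $b_3(z_*)>0$ and $\int\tilde\chi b_3>0$.

*Step 1: the grating.* We have $\dot v_1=\dot v_2=0$. For $j=3,4$ we have $\partial_1\partial_2v^0_j=\mp k^2v_j^0$, and the phase $\varphi_j$ has $\omega=\pm\sqrt2k$. Lemma 3.1(a) gives
$$\dot v_j=-\frac{i\eta kA}{2\sqrt2}\big(T_{\vartheta_j}\chi+o(1)\big)e^{i\varphi_j},\qquad j=3,4.$$
Consequently,
$$\dot a=-\operatorname{Im}(\dot v_3v_4^0+v_3^0\dot v_4)=\frac{\eta kA^2}{4\sqrt2}\sum_\pm\big(b_1+o(1)\big)e^{\pm2ikx_1}.$$

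*Step 2: Bragg scattering.* For $j\le4$, the source of $\dot p_j$ contains the phases $\psi_j$ and $\psi_j\pm2kx_1$. Among the latter,
$$\psi_2+2kx_1=\psi_1\qquad\text{and}\qquad\psi_1-2kx_1=\psi_2$$
are null. The other six have $D=4k^2$ or $D=8k^2$. Lemma 3.1(b) applies to them because $k^2=k^\epsilon\lambda$. We obtain
$$\dot p_j=\eta kB\,c_j\,e^{i\psi_j}+\eta^2k\lambda A^2B\sum_\pm c_j^\pm e^{i(\psi_j\pm2kx_1)}$$
with amplitudes $c_j$ and $c_j^\pm$. The amplitudes $c_1^+,c_3^+,c_4^+$ are $O(\lambda/k^2)=o(1)$. Since $\partial_2\partial_3p_2^0=-\frac12\lambda^2p_2^0$ and the direction of $\psi_1$ tends to $\theta_+$, Lemma 3.1(a) gives
$$c_2^+=-\frac i{16\sqrt2}\,b_2+o(1).$$

*Step 3: the second harmonic.* Put $\Psi=\psi_1+\psi_2=\psi_3+\psi_4$. The phases that occur in $\dot q$ are $\Psi$, $\Psi+2kx_1=2\psi_1$ and $\Psi-2kx_1=2\psi_2$. Each coefficient is an amplitude times a factor of polynomial size in $k$. The coefficient of $e^{2i\psi_1}$ is
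$$-\eta^2k\lambda\Omega^2A^2B^2\big(c_1^++c_2^+-c_3^+-c_4^++o(1)\big)=\frac{i\eta^2k\lambda^3A^2B^2}{16\sqrt2}\big(b_2+o(1)\big).$$
The phase $\Psi$ has $D=-4k^2$. By Lemma 3.1(b) and (4.2), its contribution to $\dot U$ is $O(k^{-\infty})$ near $\operatorname{supp}\tilde\chi$. The other two phases are null, with $\omega=2\Omega$. Near $\operatorname{supp}\tilde\chi$ we therefore have
$$\dot U=-\frac{\eta^3k\lambda^2A^2B^2}{64\sqrt2}\Big(\big(b_3+o(1)\big)e^{2i\psi_1}+b'e^{2i\psi_2}\Big)+O(k^{-\infty})$$
for some amplitude $b'$.

*Step 4: the output.* We have $\dot\rho=-\eta\tilde\chi\operatorname{Re}(\partial_t\dot U\,\overline{\partial_tp_5^0})$. The term containing $b'$ oscillates like $e^{-4ikx_1}$, so its integral is $O(k^{-\infty})$. In the other term the phases cancel, and the two time derivatives produce the factor $4\Omega^2$. Hence
$$\int\dot\rho\,dz=\frac{\eta^4k\lambda^4A^2B^3}{16\sqrt2}\Big(\int\tilde\chi b_3\,dz+o(1)\Big)+O(k^{-\infty}).$$
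As $\eta\ge k^{-1}$, the last term can be absorbed. ∎

Next we show that the linearisation is accurate when $\delta$ is polynomially small.

**Lemma 4.3.** *For every $l\ge0$ there is $C_l$ such that, for large $k$ and $|\delta|\le k^{-C_l}$, problem (4.4) has a smooth solution $V=V^0+w$ with*
$$\|w\|_{C^l(Z)}+\|\Box w\|_{C^l}+\|\rho\|_{C^l}\le k^{C_l}|\delta|,\qquad\Big|\int\rho-\delta\int\dot\rho\Big|\le k^{C_l}\delta^2 .$$
*Moreover, $\int\rho$ is continuous in $\delta$.*

*Proof.* Split $w$ into three groups $w^{(1)},w^{(2)},w^{(3)}$, corresponding to the $v_j$, the $p_j$ and $U$. Then
$$\Box w=\eta\chi(\delta\,\partial_1\partial_2+a\,\partial_2\partial_3)w+F,$$
where $F$ has the components
$$\eta\chi\delta\,\partial_1\partial_2v_j^0,\qquad\eta\chi(\delta\,\partial_1\partial_2+a\,\partial_2\partial_3)p_j^0,\qquad\eta\chi q .$$
Here $a$ is a quadratic polynomial in $w^{(1)}$ and $q$ is a quadratic polynomial in $\partial w^{(2)}$. Neither has a constant term. In particular, the source for each group involves only $\delta$ and the preceding groups.

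Take $l'$ from Proposition 1.1, applied with $l+2$ in place of $l$. All coefficients have $C^{l'}$ norm at most $K=k^C$, with $C$ depending on $l$. Substitute
$$\delta=K^{-4}\delta',\qquad w^{(i)}=K^{i-4}W^{(i)},\quad i=1,2,3 .$$
By the triangular structure, the coefficients of the resulting system in $(\delta',W)$ have $C^{l'}$ norm at most one. For $|\delta|\le cK^{-4}$, Proposition 1.1 gives a smooth solution, continuous in $\delta$, with
$$\|w\|_{C^{l+2}(Z)}\le CK^4|\delta|,\qquad\|w-\delta\dot V\|_{C^{l+2}(Z)}\le CK^8\delta^2 .$$
The assertions follow, because $\Box w$ and $\rho$ are supported in $Z$ and $\rho$ is bilinear in $\partial_tU$ and $\partial_tp_5$. By uniqueness for smooth solutions, $w$ does not depend on $l$. ∎

## 5 Proof of the Main Theorems

We now state the two results in full.

**Theorem 5.1.** *Let $0<\alpha<\frac18$. There are $\delta_*>0$ and solutions $u_\delta\in C^{1,\alpha}(M)$ of (2.2), $0\le\delta\le\delta_*$, with the following properties.*

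1. *All $u_\delta$ coincide for $t\le0$, and the component $h$ of $u_\delta$ equals $\delta$ at $(\frac12,0)$.*
2. *Each $u_\delta$ is a limit in $C^{1,\alpha}(M)$ of smooth solutions of (2.2).*
3. *The functions $u_\delta-u_0$ and $g(u_\delta)$ belong to $C^\infty(M)$.*

**Theorem 5.2.** *Let $d\ge1$, and let $u,\tilde u$ be Lipschitz solutions of (2.1) that coincide for $t\le0$. Then $u=\tilde u$ in each of the following cases:*

*(a) $\partial u,\partial\tilde u\in L^\infty_tC^{1/2}_x$;*

*(b) the system satisfies the null condition.*

**Remark 5.3.** Theorem 5.1 extends to every $d\ge3$ by adding variables on which the solutions do not depend. By property 3, the linear wave equation on each of the resulting spacetimes has smooth coefficients. The failure of uniqueness is thus a nonlinear effect.

**Remark 5.4.** For systems with a single metric, our results do not decide the range $\frac18\le\alpha<\frac12$. Nor do they decide Lipschitz uniqueness for general scalar equations or for Einstein's equations. They do show that a proof for the latter must use more than the form (1.1).

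### 5.1 Proof of Theorem 5.1

We use the construction of Section 4.2 with $k=k_n:=2^{n^3}$ and $\eta=\eta_n$, and denote the resulting objects by $V^0_n$, $w_n[\delta]$ and $\rho_n[\delta]$. Notice that $r_n$ and $\eta_n$ are both $k_n^{-o(1)}$.

*Step 1: choice of the inputs.* Define
$$\Phi_n(\delta)=\delta+\frac{r_n^2}{8\pi}\int\rho_n[\delta]\,dz .$$
By Lemmas 4.2 and 4.3, we can fix $n_0$ so that, for all $n\ge n_0$, the function $\Phi_n$ is continuous on $[0,k_n^{-C_0}]$ and satisfies there
$$\Phi_n(0)=0,\qquad\Phi_n(\delta)\ge k_n^{\gamma/2}\delta .\tag{5.1}$$
Since $\sum_{j<n}j^3$ grows like $n^4/4$, there is $\delta_*>0$ such that
$$\delta_*\prod_{j=n_0}^{n-1}k_j^{-\gamma/2}\le k_n^{-C_0}\qquad\text{for all }n\ge n_0 .$$
Given $\delta\in[0,\delta_*]$, put $\delta_{n_0-1}=\delta$. By (5.1) and the intermediate value theorem, we can choose successively $\delta_n$, $n\ge n_0$, with
$$\Phi_n(\delta_n)=\delta_{n-1},\qquad0\le\delta_n\le k_n^{-\gamma/2}\delta_{n-1}.\tag{5.2}$$
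The choice of $\delta_*$ ensures that $\delta_{n-1}\le k_n^{-C_0}$ at every step. Furthermore,
$$\delta_n=O(k_n^{-L})\qquad\text{for every }L.\tag{5.3}$$
Set
$$W_n=w_n[\delta_n]\circ y_n,\qquad R_n=r_n^{-2}\,\rho_n[\delta_n]\circ y_n .$$
The functions $\Box W_n$ and $R_n$ are supported in $Z_n$, and $W_n=E\Box W_n$. By (5.2),
$$\frac1{8\pi}\int R_n\,dz=\delta_{n-1}-\delta_n .\tag{5.4}$$

*Step 2: the background.* Choose $\kappa_0\in C_c^\infty(-10,10)$ equal to one on $[-9,9]$. Each non-zero component of $V_n^0$ is a function of $t-\theta\cdot x$ for some unit vector $\theta$. Multiply it by $\kappa_0(t-\theta\cdot x)$, compose with $y_n$, and call the resulting vector $V_n$.

Then $\Box V_n=0$, and $V_n=V_n^0\circ y_n$ near $Z_n$. By Lemma 4.1(c), $V_n=0$ near $Z_{n'}$ for $n'\ne n$. The choice of $A$ and $B$ gives
$$\|V_n\|_{C^{1,\alpha}}\le Cr_n^{-2}k_n^{\alpha-\beta},\tag{5.5}$$
and the right-hand side is summable in $n$.

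*Step 3: smooth solutions.* For $m\ge n_0$, define $u_\delta^m$ by (4.3), $\tau=t$ and
$$V=\sum_{n=n_0}^m(V_n+W_n),\qquad f=\sum_{n=n_0}^mER_n,\qquad h=\delta_m+\sum_{n=n_0}^mE^2R_n .\tag{5.6}$$
We claim that this smooth function solves (2.2). The equations for $s_j$, $\tilde s_j$ and $\tau$ hold automatically. For the others we distinguish three cases.

- Outside $\bigcup_{n\ge n_0}Z_n$ we have $S=\tilde S=0$ by Lemma 4.1(a). The equations reduce to $\Box V=0$, $\Box f=0$ and $\Box h=f$, which hold there.

- Near $Z_n$ with $n>m$, Lemma 4.1 gives $V=0$, $f=0$ and $h=\delta_m$. The equations hold trivially.

- Near $Z_n$ with $n_0\le n\le m$, Lemma 4.1 and (5.4) give
$$V=(V_n^0+w_n[\delta_n])\circ y_n,\qquad f=ER_n,\qquad h=\delta_n+E^2R_n .$$
By (4.2), the support of $R_n$ lies at later times than that of $\chi\circ y_n$. Thus $f=0$ and $h=\delta_n$ near $Z_n\cap\operatorname{supp}S$. It follows that $Pf=\Box f=R_n$ and $Ph=\Box h=f$, as required. The equations for $V$ are (4.4) multiplied by $r_n^{-2}$.

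On $Z_n\cap\operatorname{supp}S$ we have $|S|\le\eta_n\le\frac1{16}$ and $|h|\le1$. Lemma 4.3 gives $|v_j|\le2$ there, so $|a|\le8$. Hence $|Sh|,|Sa|\le\frac12$ everywhere, and $u_\delta^m$ is a solution in the sense of Definition 2.1.

*Step 4: the limit.* Fix $l$. By (5.3), Lemma 4.3 applies with this $l$ for all large $n$ and gives
$$\sum_n\big(\|\Box W_n\|_{C^l}+\|R_n\|_{C^l}\big)<\infty.$$
By (1.2), the series $\sum W_n$, $\sum ER_n$ and $\sum E^2R_n$ therefore converge in $C^l(M)$. Their sums vanish for $t\le0$.

Together with (5.5) and $\delta_m\to0$, this shows that $u_\delta^m$ converges in $C^{1,\alpha}(M)$ to a function $u_\delta$. Equation (2.1) is preserved under $C^1$ convergence, so $u_\delta$ is a solution. This proves property 2.

The background $\sum V_n$ does not depend on $\delta$. Hence $u_\delta-u_0$ is smooth and vanishes for $t\le0$. The point $(\frac12,0)$ lies strictly inside the future of every $Z_n$, so (5.4) and (5.6) give $h(\frac12,0)=\delta_{n_0-1}=\delta$. This proves property 1.

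Finally, $Sh$ is a product of smooth functions. Since $a$ vanishes at $V_n^0$, Lemma 4.3 and (5.3) show that $\sum_n\|Sa\|_{C^l(Z_n)}<\infty$ for every $l$. Thus $Sa$ is smooth as well, which completes the proof of property 3. ∎

**Remark 5.5.** The smooth solutions $u^m_{\delta_*}$ and $u_0^m$ are bounded in $C^{1,\alpha}(M)$. For $t\le0$ they differ only by the constant $\delta_m\to0$ in one component, whereas at $(\frac12,0)$ that component differs by $\delta_*$. So even among smooth solutions, a $C^{1,\alpha}$ bound gives no modulus of continuity for the dependence on the data.

### 5.2 Proof of Theorem 5.2

Let $w=\tilde u-u$, and let $\tilde g$ denote the metrics $g_I(\tilde u)$, acting componentwise. Subtracting the equations and using Taylor's formula, we obtain
$$\partial_\mu\big(\tilde g^{\mu\nu}\partial_\nu w+X^\mu w\big)=Y^\mu\partial_\mu w+Y'w\tag{5.7}$$
with bounded matrices $X^\mu,Y^\mu,Y'$. In case (a) they belong to $L^\infty_tC^{1/2}_x$.

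The function $W=e^{-\langle x\rangle}w$, where $\langle x\rangle=(1+|x|^2)^{1/2}$, satisfies an equation of the same form with coefficients in the same classes. This substitution adds only a Lipschitz term to $Y^\mu$. We have $W,\partial W\in L^\infty_tL^2$.

*Case (a).* Let $\Lambda\ge e^4$ and $\sigma=\frac12-1/\log\Lambda$. All constants below are independent of $\Lambda$. By (3.1), $\partial W\in L^\infty_tH^\sigma$, and
$$\|X^\mu W\|_{H^\sigma}\le C\sqrt{\log\Lambda}\,\|W\|_{H^\sigma},$$
because $\int_0^1r^{-2\sigma}dr=\frac12\log\Lambda$.

Decompose $Y^\mu=Y^\mu_\sharp+Y^\mu_\flat$, where $Y^\mu_\sharp$ is the mollification of $Y^\mu$ in $x$ at scale $\Lambda^{-1}$. Then $\|Y_\flat^\mu\|_{L^\infty}\le C\Lambda^{-1/2}$, and $Y_\sharp^\mu$ has the modulus of continuity $C\min(r^{1/2},\Lambda^{1/2}r)$. Since $\Lambda^{2/\log\Lambda}=e^2$, we have
$$\int_0^1\min(r,\Lambda r^2)\,r^{-1-2(1-\sigma)}\,dr\le C\log\Lambda .$$
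By (3.1), multiplication by $Y^\mu_\sharp$ has norm at most $C\sqrt{\log\Lambda}$ on $H^{1-\sigma}$, and hence on the dual space $H^{\sigma-1}$. Estimating the remaining part in $L^2$, we find
$$\|Y^\mu\partial_\mu W\|_{H^{\sigma-1}}\le C\sqrt{\log\Lambda}\,\|\partial W\|_{H^{\sigma-1}}+C\Lambda^{-1/2}.$$

Let $\Pi=\tilde g^{0\nu}\partial_\nu W+X^0W$ and $\mathcal N(t)=\|W(t)\|_{H^\sigma}+\|\Pi(t)\|_{H^{\sigma-1}}$. Lipschitz functions are bounded multipliers on $H^{\sigma-1}$, so $\|\partial W\|_{H^{\sigma-1}}\le C\mathcal N$. Lemma 3.2, applied to each component, now gives
$$\mathcal N(t)\le C\Lambda^{-1/2}+C\sqrt{\log\Lambda}\int_0^t\mathcal N(t')\,dt' .$$
By Gronwall's inequality,
$$\|W(t)\|_{L^2}\le C\Lambda^{-1/2}e^{C\sqrt{\log\Lambda}}.$$
Letting $\Lambda\to\infty$, we conclude that $W=0$.

*Case (b).* The nonlinearity is a sum of terms $\mathcal C^{\mu\nu}(u)\partial_\mu u^J\partial_\nu u^K$, with $\mathcal C=\Gamma g+B$ as in Definition 2.2. The difference of such a term at $\tilde u$ and at $u$ equals
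$$\mathcal C^{\mu\nu}(\tilde u)\partial_\nu\tilde u^K\,\partial_\mu w^J+\mathcal C^{\mu\nu}(u)\partial_\mu u^J\,\partial_\nu w^K+\big(\mathcal C^{\mu\nu}(\tilde u)-\mathcal C^{\mu\nu}(u)\big)\partial_\mu u^J\partial_\nu\tilde u^K .$$
The last summand is a bounded multiple of $w$. The vector fields multiplying $\partial w$ in the first two have bounded divergence. For the part $\Gamma g$ this follows from (2.1), and for the part $B$ it follows from antisymmetry.

We may therefore assume that $\partial_\mu Y^\mu\in L^\infty$ in (5.7), and the same then holds in the equation for $W$. Writing
$$Y^\mu\partial_\mu W=\partial_\mu(Y^\mu W)-(\partial_\mu Y^\mu)W,$$
we can apply Lemma 3.2 with $\sigma=0$ and $|J|+|R|\le C|W|$. This yields $\|W(t)\|_{L^2}\le C\int_0^t\|W\|_{L^2}\,dt'$, and hence $W=0$. ∎

## 6 Appendix

### 6.1 Small Smooth Solutions

*Proof of Proposition 1.1.* We use the classical local existence theorem and energy inequality, see [10] and [9, Chapter VI]. A smooth solution exists as long as the operator stays uniformly hyperbolic and $W$ stays bounded in $C^2$.

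Take $m=l+10$ and $l'=m+2$, and put $\mathcal E(t)=\|W(t)\|_{H^m}+\|\partial W(t)\|_{H^m}$. While $\mathcal E+|\delta|$ is below a fixed small constant, the operator is uniformly hyperbolic. Since $G^{ij}$ and $F$ have no constant term, the energy inequality then reads
$$\mathcal E(t)\le C\int_{-1}^t(\mathcal E+|\delta|)\,dt',\qquad t\le4.$$
For small $\delta$, Gronwall's inequality and a continuity argument give existence up to $t=4$, with $\mathcal E\le C|\delta|$. For $t>3$ the equation is $\Box W=0$, so the solution is global. The equation expresses higher time derivatives through $W$, $\partial_tW$ and their spatial derivatives. Sobolev embedding now gives the first estimate.

The function $W-\delta\dot W$ solves the homogeneous linearised system up to a source that is $O(\delta^2)$ in $H^{m-1}$. The difference of the solutions for $\delta$ and $\delta'$ solves a linear system with a source that is $O(|\delta-\delta'|)$ in $H^{m-1}$. The linear energy inequality and the same treatment of time derivatives give the second estimate and the continuity. ∎

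### 6.2 The Case of Two Metrics

With two metrics, a delayed wave can be compared directly with an undelayed copy. The amplifier is then shorter, and its gain matches Theorem 5.2(a).

**Theorem 6.1.** *For every $0<\alpha<\frac12$, the conclusions of Theorem 5.1 hold for the polynomial system*
$$\begin{aligned}
&\Box s_j=\Box\tilde s_j=\Box\tau=\Box v_2=0,\qquad(\Box-Sh\,\partial_2\partial_3)v_1=0,\\
&\Box f=-\tilde S\operatorname{Im}\big(\partial_tv_1\overline{\partial_tv_2}\big),\qquad\Box h=f(\partial_t\tau)^2 .
\end{aligned}$$
*Consequently, for $d\ge3$ and $0<\alpha<1$, uniqueness in $C^{1,\alpha}(M)$ holds for all systems (2.1) if and only if $\alpha\ge\frac12$.*

*Proof.* Choose $\alpha<\beta<\frac12$. Let $A=k^{-1-\beta}$, $\varphi=k(\theta_+\cdot x-t)$ and $V^0=(Ae^{i\varphi},Ae^{i\varphi})$. Replace (4.4) and the definition of $\rho$ by
$$\Box v_1=\eta\delta\chi\,\partial_2\partial_3v_1,\qquad\Box v_2=0,\qquad\rho=-\eta\tilde\chi\operatorname{Im}\big(\partial_tv_1\overline{\partial_tv_2}\big).$$
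Again $\rho=0$ for $\delta=0$. Lemma 4.3 holds with the same proof, now with a single group of unknowns. Lemma 3.1(a) gives
$$\dot v_1=-\tfrac i4\,\eta kA\,\big(T_{\theta_+}\chi+o(1)\big)e^{i\varphi},$$
and therefore
$$\int\dot\rho\,dz=\tfrac14\,\eta^2k^{1-2\beta}\Big(\int\tilde\chi\,T_{\theta_+}\chi\,dz+o(1)\Big).$$
The last integral is positive. Thus (5.1) holds with $\gamma=1-2\beta$, and the four steps of Section 5.1 apply with the terms containing $a$ and $q$ omitted. The final assertion follows by combining this example with Theorem 5.2(a). ∎
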